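\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\fh}{\mathfrak h}\newcommand{\fA}{\mathfrak A}\newcommand{\fD}{\mathfrak D}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}\newcommand{\rin}{{\rm in}}\newcommand{\out}{{\rm out}}
\newcommand{\up}{\uparrow}\newcommand{\dn}{\downarrow}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Dom}{\operatorname{Dom}}

\begin{document}
\title{Kondo effect for the Anderson model\\ at arbitrary coupling}
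\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the Anderson impurity model with a flat and infinitely wide conduction band, for arbitrary values of its parameters. We prove the \emph{Kondo effect}: in every ground state the impurity spin is completely screened, and its magnetic susceptibility is finite. We also prove that electrons at the Fermi level are scattered elastically, with the phase shift given by the Friedel sum rule, and that the conductance of the symmetric model tends to the unitary limit as the temperature goes to zero. The proofs use neither perturbation theory nor integrability.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Introduction}
The \emph{Kondo effect}, see \cite{Ko,He}, is the disappearance at low temperature of the magnetic moment of an impurity in a metal. Its standard model is due to Anderson \cite{An}, who found in the Hartree--Fock approximation that a moment forms when the Coulomb repulsion exceeds a threshold. The true ground state is expected to have no moment and a finite susceptibility, however strong the repulsion is. It is also expected to scatter electrons at the Fermi level elastically, with a phase shift equal to $\pi$ times the occupation number of the impurity. This is the \emph{Friedel sum rule}.

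The physical evidence for this picture is very strong. It includes the numerical renormalization group of Wilson \cite{Wi}, the Fermi liquid theory of Nozi\`eres \cite{No}, the Bethe ansatz \cite{TW} and boundary conformal field theory \cite{AL}. Langreth \cite{La} derived the sum rule to all orders in the repulsion. These works rely on numerics, on formal series, or on assumptions about the low energy spectrum or the thermodynamic limit.

Much less has been proved. Mattis \cite{Ma} showed that the ground state is a singlet in finite volume. This gives no information on a magnetic field which is removed after the thermodynamic limit. The sum rule was studied for independent electrons in \cite{KKN}. The transport theory of locally interacting fermions in \cite{JOP,CMP} requires a small interaction. The closest result known to us is that of Benfatto, Gallavotti and Jauslin \cite{BGJ}, who obtained a finite zero temperature susceptibility for a hierarchical version of the Kondo model. We know of no proof of screening, or of the sum rule, for the Anderson model at strong repulsion.

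In this paper we prove these statements for the wide band Anderson model, for all values of the repulsion.

\subsection{The Anderson model}
The formal Hamiltonian is
\begin{equation}\label{e:H}
\sum_{\sigma=\up,\dn}\int_\R\Big(E\,c^*_\sigma(E)c_\sigma(E)
+\sqrt{\Gamma/\pi}\,\big(c^*_\sigma(E)d_\sigma+d^*_\sigma c_\sigma(E)\big)\Big)dE+I,
\end{equation}
where
\[
I=\varepsilon(n_\up+n_\dn)+Un_\up n_\dn-hS^z,\qquad n_\sigma=d^*_\sigma d_\sigma .
\]
Here $S^z=\frac12(n_\up-n_\dn)$ and $S^+=S^x+iS^y=d^*_\up d_\dn$ are the components of the impurity spin. The width $\Gamma>0$, the level $\varepsilon\in\R$ and the repulsion $U\in\R$ are arbitrary, and $h$ is a magnetic field. The Fermi energy is $0$.

The model is a chiral Dirac field in $1+1$ dimensions, perturbed by a bounded, even and localized term. Its dynamics $\tau$ can therefore be constructed directly on the CAR algebra, in infinite volume. Thermal states and ground states are understood in the $C^*$-algebraic sense \cite{BR}.

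\subsection{Results}
We establish three forms of the Kondo effect. We denote by $\rho_\sigma$ the spectral measure of the impurity in a state $\omega$, and by $G_\sigma$ its Green function:
\[
\omega(\{\tau^t(d_\sigma),d^*_\sigma\})=\int e^{-iEt}d\rho_\sigma(E),\qquad
G_\sigma(z)=\int\frac{d\rho_\sigma(E)}{z-E}.
\]

\subsubsection{Kondo effect I}
The first result concerns scattering. We show in Thm.~\ref{t:I} that in a pure ground state, for any $h$, the outgoing field at the Fermi level equals the incoming field multiplied by $e^{2\pi i\nu}$, where $\nu=\omega(n_\sigma)\in\,]0,1[$. In particular
\begin{equation}\label{e:friedel}
\lim_{y\downarrow0}G_\sigma(iy)=-\Gamma^{-1}e^{i\pi\nu}\sin\pi\nu .
\end{equation}
Equivalently, the self-energy at the Fermi level is real and equal to $\Gamma\cot\pi\nu$.

\subsubsection{Kondo effect II}
The second result concerns the spin. We show in Thm.~\ref{t:screen} that for $h=0$ no ground state carries a magnetic moment. We then prove in Thm.~\ref{t:II} that the zero temperature susceptibility is finite, and that
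\[
|\omega(S^z)|\le C|h|
\]
for every ground state $\omega$ in a small field $h$.

\subsubsection{Kondo effect III}
The third result concerns positive temperatures. For the thermal state $\omega_\beta$ at $h=0$, set
\begin{equation}\label{e:T}
\cT_\beta=\pi\Gamma\int\frac{\beta}{4\cosh^2(\beta E/2)}\,d\rho_\up(E).
\end{equation}
By the formula of Meir and Wingreen \cite{MW}, this is the conductance of a quantum dot placed symmetrically between two leads, in units of the conductance quantum. We prove in Thm.~\ref{t:III} that for the \emph{symmetric model}, $\varepsilon=-U/2$,
\[
\lim_{\beta\to\infty}\cT_\beta=1\quad\text{for every }U,
\]
as predicted in \cite{GR,NL}. For general $\varepsilon$ we show that $\cT_\beta-\sin^2(\pi\omega_\beta(n_\up))\to0$ in $L^1_{\rm loc}(d\varepsilon)$.

Our constants are obtained by compactness, so we get no estimate of the Kondo temperature. We do not prove that the ground state is unique, and we do not treat bands of finite width.

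\subsubsection{Method}
Our starting point is the proof of the Hawking effect for interacting fermions by Bouvier and G\'erard \cite{BG}. There a collapsing star compresses wave packets to smaller and smaller scales. Such packets decouple from a bounded, even, localized interaction of any strength, and the limit state is the product of a free state and of an interacting one. We run this argument towards large scales. The wave packets are then electrons near the Fermi level, and the interacting factor is the space of ground states.

Long wave packets do cross the impurity, so a further ingredient is needed. Twisting the phase of the incoming field by $2\pi$ removes exactly one electron, as in \cite{LLL}. By gauge invariance, the same twist of the outgoing field differs from it by a time dependent shift of the impurity level. For a slow twist this shift produces the factor $e^{2\pi i\nu}$, which is the sum rule. If $h=0$, the rule holds for every spin direction, and linearity forces $\nu_\up-\nu_\dn$ to be an integer. Since $0<\nu_\sigma<1$, this integer is $0$.

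The spin created by $S^+$ must then be carried away by the band, at a cost in energy which gives the finite susceptibility. This step is a quantitative form of the lower bound on the dimension of a charged operator, familiar from \cite{AL,MS}. That a wide band carries no static polarization is known in physics as the compensation theorem \cite{An,He}.

\subsection{Plan of the paper}
Sect.~\ref{s:2} describes the one-particle dynamics. In Sect.~\ref{s:3} we construct the interacting dynamics and its wave morphisms. Gauge transformations are studied in Sect.~\ref{s:4}. The three results above are proved in Sects.~\ref{s:5}, \ref{s:6} and \ref{s:7}. Appendix~\ref{s:A} collects known facts on KMS states and on the free chiral field.

\subsection{Notations}
Scalar products $(\cdot|\cdot)$ are antilinear in the first argument. We write
\[
f(u)=(2\pi)^{-1/2}\int\hat f(E)e^{-iEu}dE,\qquad f_t=f(\cdot-t),\qquad f^\lambda=\lambda^{-1/2}f(\cdot/\lambda).
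\]
The operators of multiplication by the indicator functions of half-lines are $\one_{>t}$ and $\one_{<t}$. Operators on $L^2(\R)$ or on $\C^2$ are identified with their extensions to the tensor product. A unitary $Z$ and the automorphism $\psi(f)\mapsto\psi(Zf)$ are denoted by the same letter. The symbol of a GNS representation is omitted.

\section{One-particle dynamics}\label{s:2}
\subsection{Notations and hypotheses}
We set
\[
\fh=L^2(\R)\otimes\C^2,\qquad b=i\partial_u,\qquad r(u)=\sqrt{2\Gamma}\,e^{\Gamma u}\one_{<0}(u).
\]
Then $e^{itb}f=f_t$ and $(r|r_t)=e^{-\Gamma|t|}$. The vector $r$ is cyclic for $b$, and $(r|(z-b)^{-1}r)=(z+i\Gamma)^{-1}$ for $\operatorname{Im}z>0$. Up to unitary equivalence, these two properties characterize the quadratic part of \eqref{e:H} for $I=0$, with $r$ as the impurity orbital. The variable $u$ is the time at which an electron reaches the impurity.

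Let $P_t$ be the projection on $\C r_t$. The free scattering is described by the unitary
\begin{equation}\label{e:Theta}
\Theta=\frac{b+i\Gamma}{b-i\Gamma},\qquad \Theta f=f-\sqrt{2\Gamma}\int f(t)r_t\,dt .
\end{equation}

\subsection{Incoming and outgoing subspaces}
\begin{lemma}\label{l:dec}
One has $\Theta\one_{>t}\Theta^*=P_t+\one_{>t}$. Hence
\[
L^2(\R)=\Theta L^2(-\infty,t)\oplus\C r_t\oplus L^2(t,\infty).
\]
\end{lemma}
\begin{proof}
We may take $t=0$. By \eqref{e:Theta}, $\Theta$ maps $L^2(0,\infty)$ into $\C r\oplus L^2(0,\infty)$. It maps $L^2(-\infty,0)$ into $L^2(-\infty,0)\ominus\C r$, because $\sqrt{2\Gamma}(r|r_t)=r(t)$ for $t<0$. Since $\Theta$ is unitary, both inclusions are equalities.
\end{proof}

\begin{lemma}\label{l:mult}
Let $F\in C^1(\R,M_2(\C))$ with $F'\in L^1$. Then
\[
m_t(F):=F+\int_{-\infty}^tP_s\otimes F'(s)\,ds=\Theta\one_{<t}F\Theta^*+P_t\otimes F(t)+\one_{>t}F .
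\]
\end{lemma}
\begin{proof}
For constant $F$ this is Lemma~\ref{l:dec}. Since $F=F(-\infty)+\int\one_{>s}F'(s)ds$, it remains to evaluate the right hand side on $\one_{>s}$. The result is $\one_{>s}$ if $s>t$, and $\one_{>s}+P_s$ if $s<t$, again by Lemma~\ref{l:dec}.
\end{proof}

\section{Interacting quantum dynamics}\label{s:3}
\subsection{Construction of the dynamics}
Let $\fA$ be the CAR algebra over $\fh$, with $\psi(f)$ antilinear in $f$. For an interval $\Lambda$, let $\fA(\Lambda)$ be the subalgebra associated to $L^2(\Lambda)\otimes\C^2$. For a trace class operator $k$ we denote by $Q(k)\in\fA$ its second quantization, so that
\[
[Q(k),\psi^*(f)]=\psi^*(kf),\qquad \|Q(k)\|\le\|k\|_1.
\]
For a unit vector $v\in\C^2$ we set $d_v=\psi(r\otimes v)$ and $n_v=d_v^*d_v$. The $d_v$ generate a matrix algebra $\fD$, which contains $I$. We call $v$ \emph{admissible} if $[I,n_v]=0$. The directions $\up,\dn$ are always admissible, and all directions are admissible if $h=0$.

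The free dynamics is $\alpha^t(\psi(f))=\psi(f_t)$. As in \cite[Sect.~4]{BG}, the interacting dynamics is
\[
\tau^t(A)=R_t\alpha^t(A)R_t^*,\qquad \partial_tR_t=iR_t\alpha^t(I),\quad R_0=\one .
\]
Since $I$ is even, the CAR give
\begin{equation}\label{e:comm}
\|[\alpha^t(I),\psi(f)]\|\le C\|P_tf\|,\qquad
\|[Q(k),\alpha^t(A)]\|\le C\|A\|\,\|kP_t\|
\end{equation}
for $A\in\fD$ and $k=k^*$.

\subsection{Wave morphisms}
The next proposition is the fermionic form of the input--output relations of \cite{GC}.

\begin{proposition}\label{p:wave}
The limits
\[
\gamma^\rin(A)=\lim_{t\to-\infty}R_tAR_t^*,\qquad\gamma^\out(A)=\lim_{t\to+\infty}R_t\Theta(A)R_t^*
\]
exist on $\fA$ and define $*$-morphisms with $\gamma^\#\circ\alpha^t=\tau^t\circ\gamma^\#$. Fix $v$, and write $d=d_v$ and $\psi^\#(f)=\gamma^\#(\psi(f\otimes v))$. Then:
\begin{enumerate}
\item $\gamma^\rin(A)=A$ on $\fA(0,\infty)$, and $\gamma^\out(A)=R_T\Theta(A)R_T^*$ on $\fA(-\infty,T)$.
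\item For $f\in L^1\cap L^2$,
\begin{align*}
\psi^\out(f)&=\psi^\rin(f)-\sqrt{2\Gamma}\int\bar f(t)\tau^t(d)\,dt,\\
\{\tau^t(d),\psi^\rin(f)^*\}&=\sqrt{2\Gamma}\int_{-\infty}^tf(s)\{\tau^t(d),\tau^s(d^*)\}\,ds .
\end{align*}
\item For real $f\in C_0^\infty$,
\[
\sqrt{2\Gamma}\,\psi^\rin(f)=\int\tau^t\big((\Gamma f-f')(t)\,d-if(t)[I,d]\big)dt .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
One has $P_tf=0$ if $t$ lies to the left of the support of $f$, and $P_t\Theta f=0$ if it lies to the right. By \eqref{e:comm}, the limits are attained at finite times on $\psi(f)$ when $f$ has compact support. This gives their existence and (1). The intertwining follows from $R_tAR_t^*=\tau^t\alpha^{-t}(A)$.

In (2) we may assume $f\in C_0^\infty$. The vector
\[
F_t=\one_{>t}f+\Theta\one_{<t}f=f-\sqrt{2\Gamma}\int_{-\infty}^tf(s)r_s\,ds
\]
is orthogonal to $r_t$. Hence $R_t\psi(F_t\otimes v)R_t^*$ anticommutes with $\tau^t(d^*)$, and its derivative is $-\sqrt{2\Gamma}\bar f(t)\tau^t(d)$. Integrating gives both formulas.

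For (3) we integrate the derivative of the same expression, now with
\[
F_t=\int_t^\infty(\Gamma f-f')(s)r_s\,ds=\sqrt{2\Gamma}\,\one_{>t}f+f(t)r_t .\qedhere
\]
\end{proof}

For an invariant state $\omega$ and $f\in L^1\cap L^2$ with $\|f\|=1$, we define the elastic scattering amplitude
\[
s(f)=\omega(\{\psi^\out(f),\psi^\rin(f)^*\}).
\]
By Prop.~\ref{p:wave} (2),
\[
s(f)=1-2\Gamma\int_0^\infty(f|f_t)\,\omega(\{\tau^t(d),d^*\})\,dt .
\]
Choosing $f_0=\sqrt2\,e^{-u}\one_{>0}$ for the first formula, and taking real parts for the second, we obtain
\begin{equation}\label{e:sG}
s(f_0^\lambda)=1-2i\Gamma G_v(i/\lambda),\qquad \operatorname{Re}s(f)=1-2\pi\Gamma\int|\hat f|^2d\rho_v .
\end{equation}

\subsection{Equilibrium states}
For $\beta\in\,]0,\infty]$ let $\varphi_\beta$ be the gauge invariant quasi-free state with covariance $(1+e^{\beta b})^{-1}$. By an \emph{equilibrium state} we mean the unique $(\tau,\beta)$-KMS state $\omega_\beta$ if $\beta<\infty$, and any ground state of $\tau$ if $\beta=\infty$.

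We denote by $(\cH,\Omega)$ the GNS space and vector of such a state, by $H$ the generator of $\tau$ with $H\Omega=0$, and by $\Pi$ the projection on $\cK=\operatorname{Ker}H$. For a ground state $H\ge0$, and we set $\cH_E=\one_{[0,E]}(H)\cH$.

\begin{lemma}\label{l:states}
Let $\#$ stand for $\rin$ or $\out$. Then $\omega_\beta\circ\gamma^\#=\varphi_\beta$. For a ground state:
\begin{enumerate}
\item $\gamma^\#(\psi(f))$ vanishes on $\cH_E$ if $\hat f$ is supported in $[E,\infty[$, and so does $\gamma^\#(\psi^*(f))$ if $\hat f$ is supported in $]-\infty,-E]$;
\item $(\xi'|\gamma^\#(A)\xi)=\varphi_\infty(A)(\xi'|\xi)$ for $\xi,\xi'\in\cK$ and $A\in\fA$.
\end{enumerate}
\end{lemma}
\begin{proof}
The state $\omega_\beta\circ\gamma^\#$ is an $(\alpha,\beta)$-KMS state, hence equals $\varphi_\beta$. In (1) we may assume by density that the support does not contain $\pm E$. The operator then lowers the energy by more than $E$, while $H\ge0$. For $E=0$ the relations in (1) characterize $\varphi_\infty$, so (2) follows by polarization.
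\end{proof}

\begin{lemma}\label{l:limit}
Let $h_j\to0$ and $E_j\to0$. For each $j$, take a ground state in the field $h_j$ and a unit vector $\Phi_j\in\cH_{E_j}$. Then every weak$^*$ limit point of the states $(\Phi_j|\cdot\Phi_j)$ is a ground state for $h=0$.
\end{lemma}
\begin{proof}
For $A$ in the domain of the generator of $\alpha$, one has $(\Phi_j|A^*[H,A]\Phi_j)\ge-E_j\|A\|^2$. In the limit this is the ground state condition.
\end{proof}

\section{Gauge transformations}\label{s:4}
\subsection{Local normality}
Let $(\cH_0,\Omega_0)$ be the GNS space and vector of $\varphi_\infty$, and let $\cF(\Lambda)=\fA(\Lambda)''$ in this irreducible representation. The automorphism $\Theta$ and the dilations $\delta_\lambda:\psi(f)\mapsto\psi(f^\lambda)$ preserve $\varphi_\infty$, so they extend to $B(\cH_0)$.

Let $\cR_T$ be the von Neumann algebra generated by $\fD$ and $\cF(0,T)$. For $0\le t\le T$ one has $r_t\in\C r\oplus L^2(0,T)$. Hence $\cR_T$ contains $\alpha^t(\fD)$, $R_t$, $\tau^t(\fD)$ and $\Theta(\cF(0,T))$. By Prop.~\ref{p:wave} (1), $\gamma^\rin$ and $\gamma^\out$ extend to normal morphisms $\cF(0,T)\to\cR_T$, the first one being the inclusion.

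\begin{lemma}\label{l:normal}
The GNS representation of an equilibrium state $\omega$, restricted to the $C^*$-algebra $\fA_T$ generated by $\fD$ and $\fA(0,T)$, extends to a normal representation of $\cR_T$.
\end{lemma}
\begin{proof}
Let $(D_i)$ be a basis of monomials of $\fD$. Each $X\in\cR_T$ can be written uniquely as $\sum D_iX_i$ with $X_i\in\cF(0,T)$. The $X_i$ are recovered from $X$ using multiplication by elements of $\fD$ and the parity automorphism, so they depend normally on $X$.

On $\fA(0,T)$ the state $\omega$ equals $\varphi_\beta$, which is normal by Lemma~\ref{l:A2}. Since $|\omega(D_iX_i)|^2\le\|D_i\|^2\varphi_\beta(X_i^*X_i)$, it follows that $\omega$ is normal on $\fA_T$ for all $T$.

The vectors $BA\Omega$, with $A\in\fA_{T'}$, $T'\ge T$, and $B$ a monomial in $\Theta(\fA(-\infty,0))$, are total in $\cH$. For $0\le X\in\fA_T$,
\[
(BA\Omega|XBA\Omega)\le\|B\|^2\omega(A^*X'A),
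\]
where $X'$ is $X$ or its image under parity. Hence these vectors define normal functionals.
\end{proof}

\subsection{Incoming and outgoing twists}
Fix an admissible $v$ and let $p$ be the projection on $\C v$. A \emph{phase} on $(0,T)$ of \emph{degree} $w\in\mathbb Z$ is a real smooth function $\theta$ which equals $0$ near $]-\infty,0]$ and $2\pi w$ near $[T,\infty[$. Set $g=e^{i\theta p}$. By Prop.~\ref{p:A3} there is a unitary $V_\theta\in\cF(0,T)$ with
\[
V_\theta\psi^*(f)V_\theta^*=(-1)^w\psi^*(gf),\qquad f\in\fh .
\]
We also define an even unitary $W_\theta=W(T)\in\fA_T$ by
\[
\partial_tW(t)=i\theta'(t)\tau^t(n_v)W(t),\qquad W(0)=\one .
\]

\begin{proposition}\label{p:gauge}
There is a number $c_\theta$ of modulus one, independent of $I$, such that
\[
\gamma^\out(V_\theta)=c_\theta\,W_\theta\,\gamma^\rin(V_\theta)\quad\text{in }\cR_T .
\]
\end{proposition}
\begin{proof}
Define $V(t)\in\cR_T$ by $\partial_tV(t)=i\theta'(t)\alpha^t(n_v)V(t)$ and $V(0)=V_\theta$. Note that $\alpha^t(n_v)=Q(P_t\otimes p)$. By Lemma~\ref{l:mult},
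\[
\partial_tm_t(g)=i\theta'(t)(P_t\otimes p)\,m_t(g),\qquad m_0(g)=g,\qquad m_T(g)=\Theta g\Theta^* .
\]
Therefore
\[
V(t)\psi^*(f)V(t)^*=(-1)^w\psi^*(m_t(g)f).
\]
In particular $V(T)$ and $\Theta(V_\theta)$ implement the same automorphism of $\fA$. By irreducibility $\Theta(V_\theta)=c_\theta V(T)$, and $I$ plays no role in this identity.

On $r_t\otimes\C^2$ the operator $m_t(g)$ acts as $e^{i\theta(t)p}$. Since $I$ is even and commutes with $n_v$, it follows that $V(t)$ commutes with $\alpha^t(I)$. Hence
\[
\partial_t\big(R_tV(t)R_t^*\big)=i\theta'(t)\tau^t(n_v)\,R_tV(t)R_t^* .
\]
This gives $R_TV(T)R_T^*=W_\theta V_\theta$, and we conclude with Prop.~\ref{p:wave} (1).
\end{proof}

\subsection{Slow twists}
For a phase $\theta$ on $(0,1)$ we set $\theta_\lambda=\theta(\cdot/\lambda)$, and we take $V_{\theta_\lambda}=\delta_\lambda(V_\theta)$. The following lemma is an adiabatic theorem without a gap, in the spirit of \cite{AE}. Let $A_\ell=\ell^{-1}\int_0^\ell e^{itH}dt$.

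\begin{lemma}\label{l:adia}
Consider an equilibrium state, a unit vector $\xi\in\cK$ and a selfadjoint contraction $\nu$ on $\cK$. For all $\lambda>0$ and all integers $M\ge1$,
\[
\|W_{\theta_\lambda}\xi-e^{2\pi iw\nu}\xi\|\le C_\theta\Big(\frac1M+\sup_{|x|\le\|\theta\|_\infty}\|A_{\lambda/M}(n_v-\nu)e^{ix\nu}\xi\|\Big),
\]
where $C_\theta$ depends only on $\theta$.
\end{lemma}
\begin{proof}
Set $\xi(t)=e^{i\theta_\lambda(t)\nu}\xi\in\cK$. Then
\[
\partial_t\big(W(t)^*\xi(t)\big)=-i\theta_\lambda'(t)\,W(t)^*e^{itH}(n_v-\nu)\xi(t).
\]
We integrate over $[0,\lambda]$, divided into $M$ equal intervals. On each interval $\lambda\theta'_\lambda(t)$, $W(t)$ and $\xi(t)$ vary by $O(M^{-1})$. Replacing them by their values at the left endpoint produces a total error $O(M^{-1})$. Each of the $M$ remaining integrals is bounded by $\|\theta'\|_\infty M^{-1}$ times the supremum in the statement.
\end{proof}

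\section{Kondo effect I}\label{s:5}
\subsection{Decoupling of dilated observables}
The next proposition takes the place of the factorization lemma in \cite[Sect.~5]{BG}. We keep $v$ fixed and admissible.

\begin{proposition}\label{p:dec}
Let $\beta_0\in\{1,\infty\}$ and let $\lambda\to\infty$ along a sequence. For each $\lambda$ take an equilibrium state at inverse temperature $\beta_0\lambda$, and unit vectors $\xi,\xi^+,\xi^-$ in its GNS space. Assume that:
\begin{enumerate}
\item the three vector states, composed with $\gamma^\rin$ or $\gamma^\out$, equal $\varphi_{\beta_0\lambda}$;
\item $W_{\theta_\lambda}\xi-\xi^\pm\to0$ for each phase $\theta$ on $(0,1)$ of degree $\pm1$.
\end{enumerate}
Then for all $f\in L^2(\R)$,
\[
\psi^\out(f^\lambda)\xi-\psi^\rin(f^\lambda)\xi^+\to0,\qquad
\psi^\out(f^\lambda)^*\xi-\psi^\rin(f^\lambda)^*\xi^-\to0 .
\]
\end{proposition}
\begin{proof}
Set $|X|_0=\varphi_{\beta_0}(X^*X)^{1/2}$. One has $\varphi_{\beta_0\lambda}\circ\delta_\lambda=\varphi_{\beta_0}$. By (1) and Lemma~\ref{l:normal},
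\begin{equation}\label{e:iso}
\|\gamma^\#(\delta_\lambda X)\xi\|=\|\gamma^\#(\delta_\lambda X)\xi^\pm\|=|X|_0
\quad\text{for $X$ in $\fA$ or in $\cF(0,2)$.}
\end{equation}

Let $\theta$ have degree $\pm1$ and let $X\in\fA(1,2)$. The unitary $W_{\theta_\lambda}\in\fA_\lambda$ is even, so it commutes with $\delta_\lambda X$. Using \eqref{e:iso} twice, we get
\[
\|W_{\theta_\lambda}V_{\theta_\lambda}\xi-V_{\theta_\lambda}\xi^\pm\|
\le2|V_\theta-X|_0+\|X\|\,\|W_{\theta_\lambda}\xi-\xi^\pm\| .
\]
By Lemma~\ref{l:A1} we can choose $X$, independently of $\lambda$, so that $|V_\theta-X|_0$ is arbitrarily small. Hence the left hand side tends to $0$, and Prop.~\ref{p:gauge} yields
\begin{equation}\label{e:VV}
\gamma^\out(\delta_\lambda V_\theta)\xi-c_{\theta_\lambda}\gamma^\rin(\delta_\lambda V_\theta)\xi^\pm\to0 .
\end{equation}

We next show that $c_{\theta_\lambda}\to1$. This number does not depend on $I$, so we may take $I=0$ and $\xi=\Omega_0$. Then $\cK=\C\Omega_0$ and $\varphi_\infty(n_v)=\frac12$. By Lemma~\ref{l:adia} and the mean ergodic theorem, \eqref{e:VV} holds with $\xi^\pm=-\Omega_0$. On the other hand $\gamma^\out=\Theta$, and $\Theta\circ\delta_\lambda=\delta_\lambda\circ\Theta_\lambda$ with
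\[
\Theta_\lambda=(b+i\lambda\Gamma)(b-i\lambda\Gamma)^{-1}\to-\one\quad\text{strongly}.
\]
The second quantization of $\Theta_\lambda$ on $\cH_0$ thus converges strongly to the parity operator. As $V_\theta$ is odd, $\Theta_\lambda(V_\theta)\Omega_0\to-V_\theta\Omega_0$. Comparing with \eqref{e:VV} gives $c_{\theta_\lambda}\to1$.

Returning to the general case, we have shown that
\[
\gamma^\out(\delta_\lambda Y)\xi-\gamma^\rin(\delta_\lambda Y)\xi^+\to0
\]
for $Y$ in the linear span of the $V_\theta$ of degree $1$. By \eqref{e:iso} this property is preserved under limits in $|\cdot|_0$. It therefore holds for $Y=\psi(f\otimes v)$, first when $f\in L^2(0,1)$ by Cor.~\ref{c:A4}, and then for all $f$ by Lemma~\ref{l:A1}. Degree $-1$ gives the second assertion.
\end{proof}

\subsection{Main result I}
For a ground state we define two operators on $\cK$:
\[
\bar n_v=\Pi n_v|_\cK,\qquad\cS_v=e^{2\pi i\bar n_v}.
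\]

\begin{theorem}\label{t:I}
Let $\omega$ be a ground state and let $v$ be admissible.
\begin{enumerate}
\item Neither $0$ nor $1$ is an eigenvalue of $\bar n_v$.
\item For $\xi\in\cK$ and $f\in L^2(\R)$, as $\lambda\to\infty$,
\[
\psi^\out(f^\lambda)\xi-\psi^\rin(f^\lambda)\cS_v\xi\to0,\qquad
\psi^\out(f^\lambda)^*\xi-\psi^\rin(f^\lambda)^*\cS_v^*\xi\to0 .
\]
\item $\lim_{y\downarrow0}\big(1-2i\Gamma G_v(iy)\big)=(\Omega|\cS_v\Omega)$.
\item If $\omega$ is a factor state, in particular if it is pure, then $\bar n_v=\omega(n_v)\one$ and \eqref{e:friedel} holds.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) If $\bar n_v\xi=0$ then $d_v\xi=0$. Since $I$ commutes with $n_v$, also $d_vI\xi=0$, so $[I,d_v]\xi=0$. Prop.~\ref{p:wave} (3) gives $\psi^\rin(f)\xi=0$ for all real $f\in C_0^\infty$. By Lemma~\ref{l:states} (2) this forces $\xi=0$. The eigenvalue $1$ is excluded in the same way, using $d_v^*$.

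(2) We apply Lemma~\ref{l:adia} with $\nu=\bar n_v$. The vectors $(n_v-\bar n_v)e^{ix\bar n_v}\xi$ which appear there form a compact subset of $\cK^\perp$, and $A_\ell\to\Pi$ strongly. Hence $W_{\theta_\lambda}\xi\to\cS_v^w\xi$. By Lemma~\ref{l:states} (2), Prop.~\ref{p:dec} applies with $\xi^\pm=\cS_v^{\pm1}\xi$.

(3) We write
\begin{equation}\label{e:s}
s(f^\lambda)=(\psi^\out(f^\lambda)^*\Omega|\psi^\rin(f^\lambda)^*\Omega)+(\psi^\rin(f^\lambda)\Omega|\psi^\out(f^\lambda)\Omega).
\end{equation}
By (2) and Lemma~\ref{l:states} (2) this tends to $(\Omega|\cS_v\Omega)$. It remains to use \eqref{e:sG}.

(4) By Lemma~\ref{l:A1} we can choose $f_\pm\in L^2(\R_\pm)$ such that $c=\varphi_\infty(\psi^*(f_-\otimes v)\psi(f_+\otimes v))\ne0$. Set
\[
Y_\lambda=\psi^\out(f_-^\lambda)^*\psi^\rin(f_+^\lambda)=\psi^*(\Theta f_-^\lambda\otimes v)\,\psi(f_+^\lambda\otimes v).
\]
Since $f_\pm^\lambda\to0$ weakly and $Y_\lambda$ is even, $\|[Y_\lambda,A]\|\to0$ for all $A\in\fA$. Weak limit points of $Y_\lambda$ are therefore central, hence scalar. By (2), $\Pi Y_\lambda|_\cK\to c\,\cS_v^*$ weakly. So $\cS_v$ is a scalar. Since $0\le\bar n_v\le1$, part (1) shows that $\bar n_v$ is a scalar too.
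\end{proof}

\section{Kondo effect II}\label{s:6}
\subsection{Screening}
\begin{theorem}\label{t:screen}
Let $h=0$. For every ground state,
\[
\Pi S^x\Pi=\Pi S^y\Pi=\Pi S^z\Pi=0 .
\]
\end{theorem}
\begin{proof}
Let $(v_1,v_2)$ be an orthonormal basis of $\C^2$ and $v=2^{-1/2}(v_1+v_2)$. All three vectors are admissible, and $\gamma^\#(\psi^*(f\otimes v))$ is linear in $v$. Hence Thm.~\ref{t:I} (2) gives, for $\xi\in\cK$,
\[
\sum_{j=1,2}\gamma^\rin(\psi^*(f^\lambda\otimes v_j))\,(\cS_{v_j}^*-\cS_v^*)\xi\to0 .
\]
By Lemma~\ref{l:states} (2), the square of the norm of this vector is
\[
\|\one_{\R_+}(b)f\|^2\sum_j\|(\cS_{v_j}^*-\cS_v^*)\xi\|^2,
\]
which does not depend on $\lambda$. Thus $\cS_{v_1}=\cS_{v_2}$. The function $e^{2\pi ix}$ is injective on $]0,1[$, so $\bar n_{v_1}=\bar n_{v_2}$ by Thm.~\ref{t:I} (1). Each spin component equals $\frac12(n_{v_1}-n_{v_2})$ for a suitable basis.
\end{proof}

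\subsection{The spin current}
In this subsection we fix a ground state, for an arbitrary $h$, and set $\cH_{\rm fin}=\bigcup_E\cH_E$. We construct the incoming spin current following Mattis and Lieb \cite{ML}.

Let $\mathcal E$ be the space of functions $\theta$ with $\hat\theta\in C_0^\infty(\R\setminus\{0\})$. Let $\chi\in C_0^\infty(\R)$ be real and equal to $1$ on $[-1,1]$, and let $q=\frac12\operatorname{diag}(1,-1)$. For $\theta\in\mathcal E$ we set
\[
k_L(\theta)=\chi(b/L)\,\theta\,\chi(b/L)\otimes q,\qquad J_L(\theta)=\gamma^\rin\big(Q(k_L(\theta))\big).
\]
In the energy representation $k_L(\theta)$ has a $C_0^\infty$ kernel, so it is trace class.

\begin{lemma}\label{l:J}
For $\Phi\in\cH_{\rm fin}$ the vector $J(\theta)\Phi:=J_L(\theta)\Phi$ is independent of $L$ for large $L$. The operator $J(\theta)(1+H)^{-1}$ is bounded. On $\Dom H$ one has
\[
J(\theta)e^{-tH}=e^{-tH}J(e^{tb}\theta),\qquad t\ge0,
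\]
and for real $\zeta\in\mathcal E$,
\begin{equation}\label{e:energy}
(\Phi|J(\zeta)\Phi)^2\le\frac1{2\pi}\|\zeta\|_2^2\,\|\Phi\|^2\,(\Phi|H\Phi).
\end{equation}
\end{lemma}
\begin{proof}
Write $\pi_\pm=\one_{\R_\pm}(b)$. Let $k$ be a trace class operator which commutes with $\pi_\pm$ and is supported in $\{|b|\ge E\}$. By Lemma~\ref{l:states} (1), $\gamma^\rin(Q(k))$ acts on $\cH_E$ as the number $\tr(\pi_-k)$.

For large $L,L'$ this applies to $k_{L'}(\theta)-k_L(\theta)$, and the trace vanishes because $\tr q=0$. So $J(\theta)$ is well defined. Since $\tau^t(J_L(\theta))=J_L(e^{itb}\theta)$, it shifts the energy by amounts in $\operatorname{supp}\hat\theta$. Hence it preserves $\cH_{\rm fin}$, where $[H,J(\theta)]=J(b\theta)$ and the formula for $J(\theta)e^{-tH}$ hold.

The same remark applies to $[k_1,k_2]$, with $k_j=k_L(\theta_j)$. Since $\tr q^2=\frac12$, we obtain on $\cH_{\rm fin}$
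\[
[J(\theta_1),J(\theta_2)]=\tr(\pi_-k_1\pi_+k_2)-\tr(\pi_-k_2\pi_+k_1)=\frac i{4\pi}\int\theta_1\theta_2'\,du .
\]

Suppose that $\hat\theta$ is supported in $]-\infty,-\eta]$, and normalize $B=J(\theta)$ so that $[B,B^*]=1$, where $B^*=J(\bar\theta)$. For $n>E/\eta$ the operator
\[
B^*B(B^*B-1)\cdots(B^*B-n+1)=B^{*n}B^n
\]
vanishes on $\cH_E$. Hence $\|B\Phi\|^2\le E\eta^{-1}\|\Phi\|^2$ and $\|B^*\Phi\|^2\le(1+E\eta^{-1})\|\Phi\|^2$ on $\cH_E$. It follows that for each $\theta\in\mathcal E$ the norm of $J(\theta)$ on $\cH_E$ is $O((1+E)^{1/2})$. Summing over dyadic energy shells shows that $J(\theta)(1+H)^{-1}$ is bounded.

The same bound shows that for real $\theta$ and $\Phi\in\cH_{\rm fin}$, the series defining $\Psi=e^{iJ(\theta)}\Phi$ converges absolutely in the graph norm of $H$. The commutation relations then give
\[
0\le(\Psi|H\Psi)=(\Phi|H\Phi)-(\Phi|J(\theta')\Phi)+\frac1{8\pi}\|\theta'\|_2^2\|\Phi\|^2 .
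\]
Taking $\theta'=x\zeta$ and minimizing over $x\in\R$ proves \eqref{e:energy}. The statements extend to $\Dom H$ by continuity.
\end{proof}

\begin{lemma}\label{l:ward}
Let $\theta\in\mathcal E$ be real and $S_\theta=\int_{-\infty}^0\theta'(u)\tau^u(S^z)du$. As quadratic forms on $\Dom H$,
\[
[J(\theta),S^+]=\theta(0)S^+-[S_\theta,S^+].
\]
\end{lemma}
\begin{proof}
Set
\[
X_t=Q(k_L(\theta))+\int_{-\infty}^t\theta'(u)\alpha^u(S^z)du,\qquad\epsilon_L(t)=\|(k_L(\theta)-\theta q)P_t\| .
\]
The functions $\chi(b/L)r$ decrease rapidly, uniformly in $L\ge1$. Hence $\epsilon_L(t)\le C(1+t^2)^{-1}$, and $\epsilon_L\to0$ pointwise and in $L^1$.

Since $\alpha^u(S^z)=Q(P_u\otimes q)$, Lemma~\ref{l:mult} and \eqref{e:comm} give
\[
\big\|[X_t,\alpha^t(A)]-\theta(t)\alpha^t([S^z,A])\big\|\le C\|A\|\epsilon_L(t),\qquad A\in\fD .
\]
We first take $A=I$, which commutes with $S^z$. This shows that
\[
\partial_t(R_tX_tR_t^*)=\theta'(t)\tau^t(S^z)+O(\epsilon_L(t)).
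\]
Integrating over $]-\infty,0]$, we get $\|X_0-J_L(\theta)-S_\theta\|\to0$. We then take $A=S^+$ and $t=0$, which gives $[X_0,S^+]\to\theta(0)S^+$. This proves the identity on $\cH_{\rm fin}$, hence on $\Dom H$.
\end{proof}

\subsection{Main result II}
For a ground state and a spin component $S$, the static susceptibility is
\[
\chi(S)=2\|H^{-1/2}S\Omega\|^2=4\int_0^\infty\|e^{-tH}S\Omega\|^2dt\in[0,\infty].
\]

\begin{theorem}\label{t:II}
Fix $\Gamma,\varepsilon,U$ and $a\in\,]\frac12,1[$. There exist $h_0,C>0$ such that the following holds for $|h|\le h_0$ and for every ground state $\omega$.
\begin{enumerate}
\item $\|e^{-tH}S^+e^{-tH}\|\le C(1+t)^{-a}$ for all $t\ge0$.
\item $\chi(S^x)\le C$ and $\chi(S^y)\le C$. If $h=0$, also $\chi(S^z)\le C$.
\item $|\omega(S^z)|\le C|h|$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Write $D(t)=\|e^{-tH}S^+e^{-tH}\|\le1$. If (1) fails, there are fields $h_j\to0$, ground states, and times $T_j$ with $T_j^aD(T_j)\to\infty$. Let $t=t_j$ maximize $s^aD(s)$ over $[0,T_j]$. Then $t_j\to\infty$ and
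\begin{equation}\label{e:max}
D(xt)\le x^{-a}D(t),\qquad0<x\le1 .
\end{equation}
We omit the index $j$ and set
\[
\hat H=tH,\qquad X=D(t)^{-1}e^{-\hat H}S^+e^{-\hat H},
\]
so that $\|X\|=1$. Choose a real $\zeta\in\mathcal E$ and put $\theta=(\cosh b)^{-1}\zeta$. Since $\int\cosh^{-2}E\,dE=2$, taking $\hat\zeta$ close to $1/\cosh$ in $L^2$ ensures that
\begin{equation}\label{e:choice}
\pi\,\theta(0)^2>a\|\zeta\|_2^2 .
\end{equation}
Let $\vartheta=\theta(\cdot/t)$.

\emph{Step 1: the last term in Lemma~\ref{l:ward} is negligible.} We claim that
\begin{equation}\label{e:err}
\epsilon_j:=D(t)^{-1}\|e^{-\hat H}[S_\vartheta,S^+]e^{-\hat H}\|\to0 .
\end{equation}
Let $\Pi_0=\one_{[0,1[}(\hat H)$ and $\Pi_n=\one_{[2^{n-1},2^n[}(\hat H)$ for $n\ge1$. By \eqref{e:max},
\[
\|\Pi_nS^+e^{-\hat H}\|\le eD(2^{-n}t)\le e\,2^{an}D(t).
\]
We have $S_\vartheta=\int_{-\infty}^0\theta'(u)e^{iu\hat H}S^ze^{-iu\hat H}du$. An integration by parts shows that $[\hat H,S_\vartheta]$ is bounded uniformly in $j$. Hence
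\[
\|e^{-\hat H}S_\vartheta\Pi_n\|\le C2^{-n}.
\]
By Lemma~\ref{l:limit} and Thm.~\ref{t:screen}, $\|\one_{[0,E]}(\hat H)S^z\one_{[0,E]}(\hat H)\|\to0$ as $j\to\infty$, for every $E$. So $\|e^{-\hat H}S_\vartheta\Pi_n\|\to0$ for every $n$.

We insert $\sum\Pi_n$ between $S_\vartheta$ and $S^+$. Since $a<1$, dominated convergence shows that the contribution of $S_\vartheta S^+$ to \eqref{e:err} tends to $0$. The term $S^+S_\vartheta$ is treated in the same way after taking adjoints.

\emph{Step 2: an upper bound on the energy.} Fix $j$. Take a sequence of unit vectors $\Phi$ with $\|X^*\Phi\|\to1$, and set $\Phi_2=X^*\Phi$, $\Phi_1=X\Phi_2$. Along this sequence $\|\Phi_i\|\to1$ and $X^*\Phi_1-\Phi_2\to0$. By \eqref{e:max}, $\|e^{\hat H/2}\Phi_i\|\le2$, so $\|\hat H\Phi_i\|$ is bounded. Passing to a subsequence, we may assume that $(\Phi_i|\hat H\Phi_i)\to E_i$.

For $0<x<1$, \eqref{e:max} gives
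\[
\|\Phi_1\|^2=(\Phi_1|X\Phi_2)\le(1-x)^{-a}\|e^{-x\hat H}\Phi_1\|\,\|e^{-x\hat H}\Phi_2\| .
\]
In the limit, $1\le(1-x)^{-2a}(1-2xE_1+Cx^2)(1-2xE_2+Cx^2)$. Letting $x\to0$, we obtain
\begin{equation}\label{e:upper}
E_1+E_2\le a .
\end{equation}

\emph{Step 3: the contradiction.} We evaluate Lemma~\ref{l:ward}, for the function $\vartheta$, between $e^{-\hat H}\Phi_1$ and $e^{-\hat H}\Phi_2$. With $J^+=J(e^{tb}\vartheta)$, this gives
\[
\big|(J^+\Phi_1|\Phi_1)-(X^*\Phi_1|J^+\Phi_2)-\theta(0)\|\Phi_1\|^2\big|\le\epsilon_j .
\]
Since $\|J^+\Phi_2\|$ is bounded along the sequence, we may replace $X^*\Phi_1$ by $\Phi_2$ in the limit. The real part of $e^{tb}\vartheta$ is $\zeta(\cdot/t)$, whose squared $L^2$ norm is $t\|\zeta\|_2^2$. Taking real parts and using \eqref{e:energy} and \eqref{e:upper}, we find
\[
|\theta(0)|\le\epsilon_j+\frac{\|\zeta\|_2}{\sqrt{2\pi}}\big(\sqrt{E_1}+\sqrt{E_2}\big)\le\epsilon_j+\|\zeta\|_2\sqrt{a/\pi}.
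\]
As $j\to\infty$ this contradicts \eqref{e:choice}. This proves (1).

(2) For $S=S^x$ or $S^y$ one has $\|e^{-tH}S\Omega\|\le D(t)$, and $2a>1$. For $h=0$ the set of ground states is invariant under spin rotations, which gives the bound for $S^z$.

(3) We use the Bogoliubov inequality. Let $(\eta_n)_{n\ge0}$ be the Hermite basis of $L^2(\R)$, let $\sigma_y$ be the second Pauli matrix, and set
\[
k_M=\sum_{n<M}(1-n/M)\,|\eta_n)(\eta_n|,\qquad Q_M=Q(k_M\otimes\tfrac12\sigma_y).
\]
In this basis $b$ is tridiagonal, with entries $O(\sqrt{n+1})$. Hence $\|[k_M,[b,k_M]]\|_1=O(M^{-1/2})$. Since also $k_M\to\one$ strongly, we have in norm
\[
[Q_M,S^x]\to[S^y,S^x]=-iS^z,\qquad[Q_M,[H,Q_M]]\to[S^y,[I,S^y]]=hS^z .
\]
By the Cauchy--Schwarz inequality,
\begin{align*}
|\omega([Q_M,S^x])|^2&\le4\|H^{1/2}Q_M\Omega\|^2\|H^{-1/2}S^x\Omega\|^2\\
&=\omega([Q_M,[H,Q_M]])\,\chi(S^x).
\end{align*}
Letting $M\to\infty$ gives $\omega(S^z)^2\le h\,\omega(S^z)\chi(S^x)$, and (3) follows from (2).
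\end{proof}

\section{Kondo effect III}\label{s:7}
In this section $h=0$.

\subsection{Preparations}
For $A=A^*\in\fA$, let $\mu_{\beta,A}$ be the spectral measure of $H$ in the vector $(A-\omega_\beta(A))\Omega$. The Duhamel variance of $A$ is
\[
\Var_\beta(A)=\int\frac{\tanh(\beta E/2)}{\beta E/2}\,d\mu_{\beta,A}(E).
\]
Its square root is a seminorm, and $\beta\Var_\beta(A)$ is the isothermal susceptibility of $A$, see Subsect.~\ref{ss:A1}. Let $N=n_\up+n_\dn$.

\begin{lemma}\label{l:var}
\begin{enumerate}
\item $\Var_\beta(S^z)\to0$ as $\beta\to\infty$.
\item If $\varepsilon=-U/2$, then $\omega_\beta(n_\up)=\frac12$ and $\Var_\beta(N)\to0$.
\item For every $U$, $\int_\R\Var_\beta(N)\,d\varepsilon\le2/\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It suffices to consider sequences $\beta\to\infty$ along which $\omega_\beta$ converges to a ground state. One has $\omega_\beta(S^z)=0$ by symmetry. The Fourier transforms of the $\mu_{\beta,S^z}$ converge pointwise, so these measures converge weakly to the spectral measure $\mu$ of $S^z\Omega$ in the limit state. Hence $\limsup\Var_\beta(S^z)\le\mu([-\eta,\eta])$ for all $\eta>0$. By Thm.~\ref{t:screen}, $\mu(\{0\})=0$.

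(2) In this case $I=U(n_\up-\frac12)(n_\dn-\frac12)$ up to a constant. Consider the automorphism which fixes $\psi_\up(f)$ and maps $\psi_\dn(f)$ to $\psi_\dn^*(\bar f)$. It commutes with $\alpha$, changes $U$ into $-U$, and exchanges $2S^z$ with $N-1$. So (2) follows from (1) and from $\omega_\beta(S^z)=0$, applied to both signs of $U$.

(3) One has $\partial_\varepsilon\omega_\beta(N)=-\beta\Var_\beta(N)$ and $0\le N\le2$.
\end{proof}

\subsection{Main result III}
\begin{theorem}\label{t:III}
Let $\Gamma>0$, $U\in\R$, and let $\cT_\beta$ be defined by \eqref{e:T}.
\begin{enumerate}
\item If $\varepsilon=-U/2$, then $\lim_{\beta\to\infty}\cT_\beta=1$.
\item As a function of $\varepsilon$, $\cT_\beta-\sin^2(\pi\omega_\beta(n_\up))\to0$ in $L^1_{\rm loc}(\R)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix $\varepsilon$ and a sequence $\beta\to\infty$ along which $\Var_\beta(N)\to0$. Then $\Var_\beta(n_\up)\to0$ by Lemma~\ref{l:var} (1). We apply Lemma~\ref{l:adia} with $\lambda=\beta$, $\xi=\Omega$ and $\nu=\omega_\beta(n_\up)$. The inequality
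\[
\Big(\frac{\sin(x/M)}{x/M}\Big)^2\le2M\,\frac{\tanh x}x
\]
shows that $\|A_{\beta/M}(n_\up-\nu)\Omega\|^2\le2M\Var_\beta(n_\up)$, which tends to $0$ for each $M$. Hence Prop.~\ref{p:dec} applies with $\beta_0=1$ and $\xi^\pm=e^{\pm2\pi i\nu}\Omega$. By \eqref{e:s},
\[
s(f^\beta)-e^{2\pi i\nu}\to0 .
\]
We choose $\hat f(E)=(2\cosh(E/2))^{-1}$. Then \eqref{e:sG} reads $\operatorname{Re}s(f^\beta)=1-2\cT_\beta$. Therefore $\cT_\beta-\sin^2\pi\nu\to0$ along the sequence.

Statement (1) now follows from Lemma~\ref{l:var} (2). By Lemma~\ref{l:var} (3), every sequence $\beta\to\infty$ has a subsequence along which $\Var_\beta(N)\to0$ for almost every $\varepsilon$. Since $s(f^\beta)$ is uniformly bounded, dominated convergence gives (2).
\end{proof}

\appendix
\section{}\label{s:A}
We collect here the known results used in the text.

\subsection{KMS states}\label{ss:A1}
The following facts can be found in \cite[Sects.~5.2--5.4]{BR}. For $\beta<\infty$, $\varphi_\beta$ is the unique $(\alpha,\beta)$-KMS state. A bounded perturbation of the dynamics induces a bijection between KMS states, so $\omega_\beta$ exists and is unique. If $I$ is replaced by $I-xA$, then $\partial_x\omega_\beta(A)=\beta\Var_\beta(A)$. Weak$^*$ limit points of $\omega_\beta$ as $\beta\to\infty$ are ground states.

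\subsection{Local algebras of the chiral field}
Set $\varrho_\beta=(1+e^{\beta b})^{-1}$ for $\beta\in\,]0,\infty]$. The first lemma is the Reeh--Schlieder property.

\begin{lemma}\label{l:A1}
Let $\Lambda$ be a nonempty open interval. Then $L^2(\Lambda)$ is dense in $L^2(\R)$ for each of the seminorms $\|\varrho_\beta^{1/2}f\|$ and $\|(1-\varrho_\beta)^{1/2}f\|$. The GNS vector of $\varphi_\beta$ is cyclic for $\fA(\Lambda)$.
\end{lemma}
\begin{proof}
If $g$ is orthogonal to $\varrho_\beta^{1/2}L^2(\Lambda)$, then $\varrho_\beta^{1/2}g$ vanishes on $\Lambda$. Its Fourier transform decays exponentially at $+\infty$, so it is the boundary value of a function holomorphic in a strip. It therefore vanishes identically. The second seminorm is treated in the same way.

The GNS space is a Fock space. In it, the creation parts of $\psi^*(f)$ and $\psi(f)$ create respectively a particle $(1-\varrho_\beta)^{1/2}f$ and a hole $\varrho_\beta^{1/2}f$. Cyclicity follows by induction on the number of particles and holes.
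\end{proof}

\begin{lemma}\label{l:A2}
If $\Lambda$ is bounded, the restriction of $\varphi_\beta$ to $\fA(\Lambda)$ extends to a normal state on $\cF(\Lambda)$.
\end{lemma}
\begin{proof}
The operator $\varrho_\beta-\varrho_\infty$ has a smooth kernel, so its compression to $L^2(\Lambda)$ is trace class. Two gauge invariant quasi-free states whose covariances differ by a trace class operator are quasi-equivalent \cite{PS}.
\end{proof}

\subsection{The boson--fermion correspondence}
Fix a unit vector $v$, with projection $p$. Let $\cF_v\subset\cF(0,T)$ be the von Neumann algebra generated by the $\psi(f\otimes v)$ with $f\in L^2(0,T)$.

\begin{proposition}\label{p:A3}
For each phase $\theta$ on $(0,T)$ of degree $w$ there is a unitary $V_\theta\in\cF_v$, unique up to a scalar, such that
\[
V_\theta\psi^*(f)V_\theta^*=(-1)^w\psi^*(e^{i\theta p}f),\qquad f\in\fh .
\]
It lowers the number of fermions by $w$. The $V_\theta$ generate $\cF_v$.
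\end{proposition}

See \cite{CR} for the implementers and their charge, and \cite{Wa} for the local algebras. That $V_\theta\in\cF_v$ is a consequence of twisted duality. The last statement is the local form of the boson--fermion correspondence, and we recall how it is obtained.

The loop group of $U(1)$ acts irreducibly on the Fock space of one component. By the Reeh--Schlieder argument, the vacuum is then cyclic in that space for the algebra generated by the $V_\theta$. This algebra is invariant under the modular group of $\cF_v$, which acts by M\"obius transformations. By Takesaki's theorem it equals $\cF_v$.

\begin{corollary}\label{c:A4}
For $f\in L^2(0,T)$, the operator $\psi(f\otimes v)$ belongs to the $\sigma$-strong closure of the linear span of the $V_\theta$ of degree $1$. The same holds for $\psi^*(f\otimes v)$ with degree $-1$.
\end{corollary}
\begin{proof}
By uniqueness, the span of all the $V_\theta$ is a $*$-algebra, so it is $\sigma$-weakly dense in $\cF_v$. Averaging over the gauge group gives a normal projection on the operators of a given charge, which selects the corresponding degree. Finally, the $\sigma$-weak and $\sigma$-strong closures of a linear subspace coincide.
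\end{proof}

\end{document}
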